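\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\half}{\tfrac{p_1}{2}}
\DeclareMathOperator{\Wit}{Wit}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
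\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The Witten genus of a biquotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Stolz's conjecture for biquotients: the Witten genus of every
string biquotient of positive dimension is zero. More generally, let a
compact connected semisimple group $G$ act on a closed manifold $N$, and
let a subgroup $H$ act freely with string quotient. We show that the
Witten genus of $N/H$ vanishes as soon as some $G$-orbit has larger
dimension than $H$. No group is required to act on $N/H$. The proof
realizes the genus by a Weyl-invariant class in the higher cohomology of
a line bundle of Looijenga.
\end{abstract}

\keywords{Witten genus, biquotient, Looijenga line bundle, rigidity}
\subjclass[2020]{Primary 58J26; Secondary 55N34, 57S15, 53C20}
\maketitle

\section{Introduction}\label{sec-intro}

Let $\Lambda\subset\C$ be a lattice, let $C=\C/\Lambda$, and let $\sigma$
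be the Weierstrass sigma function of $\Lambda$. For a real vector bundle
$\xi$ with total Pontrjagin class $\prod(1+t_j^2)$, put
\[
   \cW(\xi)=\prod_j \frac{t_j}{\sigma(t_j)} .
\]
A closed oriented manifold $M$ is \emph{string} if it is spin and
$\half(M)=0$ in $H^4(M;\Z)$. Its \emph{Witten genus} is
\[
   \Wit(M)=\int_M \cW(TM),
\]
which is a modular form when regarded as a function of $\Lambda$. Stolz
\cite{Stolz} conjectured that $\Wit(M)=0$ if $M$ carries a metric of
positive Ricci curvature.

Let $\Gamma$ be a compact connected Lie group. A closed subgroup
$H\subset\Gamma\times\Gamma$ acts on $\Gamma$ by
$(a,b)\gamma=a\gamma b^{-1}$. If every element of $H$ which has a fixed
point acts trivially, then the orbit space is a manifold, the
\emph{biquotient} $\Gamma/\!/H$. Biquotients are the basic source of
manifolds of nonnegative sectional curvature, and those with finite
fundamental group admit positive Ricci curvature \cite{ST}. They are
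therefore a natural test for the conjecture. The homogeneous case is in
\cite{Stolz}, but to our knowledge the general case has remained open. We
settle it.

\begin{Theorem}[\ref{t-biq}]\label{t-biq-intro}
The Witten genus of a string biquotient of positive dimension is zero.
\end{Theorem}

The only symmetry which a biquotient visibly has comes from the
normalizer of $H$, and this may contain no non-abelian connected group
beyond $H$ itself. Our main result says that symmetry of the total space
is enough, even when none of it descends.

\begin{Theorem}[\ref{t-main}]\label{t-main-intro}
Let $G$ be a compact connected semisimple Lie group acting smoothly on a
closed connected manifold $N$. Let $H\subset G$ be a closed subgroup
which acts freely, and suppose that $M=N/H$ is string. If some $G$-orbit
has dimension greater than $\dim H$, then $\Wit(M)=0$.
\end{Theorem}

The hypothesis on orbits says that $\dim N/G<\dim M$. So the theorem also
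covers quotients of the kind which occur in the constructions of
nonnegative curvature in \cite{GZ,GKS}.

\begin{Corollary}
Let a compact connected semisimple group act on a closed connected
manifold with cohomogeneity one. Then every string quotient by a freely
acting closed subgroup has vanishing Witten genus.
\end{Corollary}

Indeed, either the quotient has dimension one and there is nothing to
prove, or Theorem~\ref{t-main-intro} applies.

\begin{Remark}
Neither the orbit condition nor the string condition can be dropped. For
the first, take $G=H$ and $N=M\times H$ with $M$ arbitrary. For the
second, $\int\cW(TM)$ is a nonzero multiple of the Eisenstein series of
weight four when $M=\mathbb{H}P^2$.
\end{Remark}

The vanishing theorems obtained so far from group actions concern a group
acting on $M$, or along the fibres of a bundle with total space $M$; see
\cite{DessaiSurvey} for a survey. Liu \cite{Liu} proved vanishing for a
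nontrivial circle action whose equivariant $p_1$ is pulled back from
$BS^1$. Dessai \cite{Dessai} and independently H\"ohn deduced it for any
nontrivial action of $S^3$. Their theorem is the case $H=1$ of
Theorem~\ref{t-main-intro}. The vanishing for bundles $P\times_{G_0}Y$
with $G_0$ semisimple and acting nontrivially on $Y$
\cite{Stolz,Dessai} is the case in which $N=P\times Y$,
$G=G_0\times G_0$, and $H$ is the diagonal. Wiemeler proved vanishing
when a torus of rank greater than $b_2(M)$ acts effectively
\cite{WiemelerNote}, and for toric manifolds \cite{WiemelerToric}. For
biquotients, Singhof \cite{Singhof} showed that the Pontrjagin numbers
vanish when the ranks are unequal. In the case of equal rank there is a
classification when $\Gamma$ is simple \cite{Eschenburg}, but none in
general, and there are infinitely many rational homotopy types already in
dimension six \cite{Totaro}. We use no classification.

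Our starting point is Ando's account of the equivariant sigma orientation
\cite{Ando}. Let $T$ be a maximal torus of $G$, with cocharacter lattice
$\check T$ and Weyl group $W$. In that account an equivariant class of
degree four, the \emph{anomaly}, determines one of Looijenga's line
bundles \cite{Looijenga} over $\check T\otimes C$. The local expressions
in the sigma function attached to the various fixed sets then take values
in this bundle, and they do not depend on any choices. Ando uses the
absence of choices to prove that his Thom class is natural. We use it to
obtain invariance under $W$, a group which does not act on $M$ at all.

Two further ideas are needed. First, when $H$ has rank $r$, the fixed
point data of $N$ live in codimension $r$ in $\check T\otimes C$. They
assemble to a class
\[
   c\in H^r(\check T\otimes C,\cL^{-1})^W
\]
from which $\Wit(M)$ can be recovered. For $r=0$ this is Liu's theta
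function, and it vanishes for reasons of degree. For $r>0$ the group need
not be zero. However, if $\Wit(M)\neq0$, then a certain linear map $E$,
built from the Lie algebras of $H$ and of an isotropy group, does not
decrease lengths. Second, because $H$ acts freely, $|\det(w-E)|$ is a
nonzero constant as $w$ runs through a Weyl group. An average over $w$
shows that these two properties are incompatible.

Some of the technique is borrowed from elsewhere. The cancellation of
poles in \S\ref{sec-transfer} plays the part of the transfer formula of
Bott and Taubes \cite{BT}, and we prove it by Liu's method of changing the
basis of $\Lambda$. The passage from $N/H$ to the quotient by a maximal
torus is the one used in \cite{Martin}. Residues on powers of an elliptic
curve were used to compute elliptic genera in \cite{ChenHan,BEHT}.

We fix notation in \S\ref{sec-notation}. In \S\ref{sec-anomaly} we
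produce the anomaly, and in \S\ref{sec-theta} we describe the invariant
cohomology of the associated line bundle. The class $c$ is constructed in
\S\ref{sec-class}. Theorem~\ref{t-main-intro} is proved in
\S\ref{sec-vanishing} and Theorem~\ref{t-biq-intro} in \S\ref{sec-biq}.

\section{Notation}\label{sec-notation}

\subsection{Tori and quadratic forms}

For a torus $T$ we write
\[
   \ft=\check T\otimes\R,\qquad V_T=\check T\otimes\C,\qquad
   A_T=\check T\otimes C .
\]
Characters of $T$ are viewed as linear forms on $V_T$ and as classes in
$H^2(BT;\Z)$. The one-dimensional representation with character $\mu$ is
$\C_\mu$. The Borel construction of a $T$-space $N$ is $N_T$.

If $I$ is a quadratic form on $\ft$, we also write $I$ for the symmetric
bilinear form with $I(v,v)=I(v)$. We call $I$ \emph{integral} if
$I(\check T,\check T)\subset\Z$. Equivalently, $I=\sum n_j\mu_j^2$ for
some integers $n_j$ and characters $\mu_j$.

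A real representation $U$ of $T$ is the sum of a trivial representation
and some $\C_{w_j}$. We put
\[
   B_U=\sum_j w_j^2=p_1(U).
\]
This form is additive in $U$ and positive semidefinite, and it is zero
only if $U$ is trivial.

\subsection{Looijenga's line bundles}

For $\omega\in\Lambda$ one has
\[
   \sigma(z+\omega)=\psi(\omega)\,e^{\eta(\omega)(z+\omega/2)}\,\sigma(z).
\]
Here $\eta\colon\Lambda\to\C$ is additive, and $\psi(\omega)$ is $1$ on
$2\Lambda$ and $-1$ elsewhere. Let $I=\sum n_j\mu_j^2$ be an integral
form. We write $\cL(I)$ for the line bundle on $A_T$ whose local sections
are the holomorphic functions on $V_T$ which transform like
$\prod\sigma(\mu_j)^{n_j}$. That is,
\begin{equation}\label{eq-auto}
   f(v+m\omega)=\psi(\omega)^{I(m)}\,
   e^{\eta(\omega)\left(I(m,v)+\omega I(m)/2\right)}\,f(v)
   \qquad(m\in\check T,\ \omega\in\Lambda).
\end{equation}
This depends only on $I$. Automorphisms of $T$ which preserve $I$ act on
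$\cL(I)$ by substitution. The pull-back of $\cL(I)$ along
$z\mapsto v+mz$ has degree $I(m)$ on $C$. Hence $I\geq0$ if $\cL(I)$ has
a nonzero global section. If $I$ is positive definite then $\cL(I)$ is
ample.

\subsection{Local cohomology}\label{sec-lc}

Let $Z$ be a closed analytic subset of pure codimension $r$ in a complex
manifold $A$, with ideal $\mathcal I$. For a line bundle $\cM$ put
\[
   \cH^r_Z(\cM)=\varinjlim_k\,\mathcal{E}xt^r(\cO/\mathcal I^k,\cM).
\]
We use the following standard facts; see \cite{Hartshorne} and
\cite[Chapter 5]{GH}.
\begin{enumerate}
\item[(L1)] The analogous sheaves in degrees below $r$ vanish. So for $A$
compact, a global section of $\cH^r_Z(\cM)$ is a cohomology class with
supports in $Z$. It gives a class in $H^r(A,\cM)$ which is zero on
$A\smallsetminus Z$.
\item[(L2)] A section which vanishes at the general points of $Z$ is zero.
If $Z'\supset Z$ also has pure codimension $r$, then $\cH^r_Z(\cM)$
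consists of the sections of $\cH^r_{Z'}(\cM)$ which vanish at the general
points of $Z'\smallsetminus Z$.
\item[(L3)] If $Z$ is the zero set of $P_1,\dots,P_r$, then local sections
are represented by fractions $[g/P_1^{k}\cdots P_r^{k}]$. The fraction
$[g/P_1\cdots P_r]$ is annihilated by each $P_i$. Applying a matrix
$a\in GL_r(\C)$ to the $P_i$ divides it by $\det a$.
\item[(L4)] Let $Y\subset A$ be a compact connected submanifold of
dimension $r$ which meets $Z$ in finitely many points. Restriction to $Y$
is given locally by restricting fractions, provided that their
denominators have isolated common zeros on $Y$. The trace of a class in
$H^r(Y,\Omega^r)$ with finite support is, up to a nonzero constant, the
sum of its Grothendieck residues.
\end{enumerate}

\section{The anomaly}\label{sec-anomaly}

From here until the end of \S\ref{sec-vanishing}, $G$ is a compact
connected semisimple group acting on a closed connected manifold $N$, the
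closed subgroup $H$ acts freely, and $M=N/H$ is string. The lattice
$\Lambda$ is arbitrary and fixed.

\subsection{Passage to a finite cover}

\begin{Lemma}\label{l-cover}
In proving Theorem~\ref{t-main-intro} we may assume that $\dim M$ is
even, that $H$ is connected, and that the map $\pi_1G\to H_1(N;\Z)$
induced by an orbit is zero.
\end{Lemma}

\begin{proof}
The genus is zero in odd dimensions. A finite cover of $M$ is string, and
its genus is a positive multiple of $\Wit(M)$. So we may replace $H$ by
its identity component.

Suppose that $\pi_1G\to H_1(N;\Z)$ is not zero. Choose a finite quotient
of $H_1(N;\Z)$ in which $\pi_1G$ has nonzero image, and let $N'\to N$ be
the corresponding cover. Let $G'\to G$ be the cover for which $\pi_1G'$
is the kernel of the map from $\pi_1G$ to this quotient. Then $G'$ acts
on $N'$, and the nontrivial elements of $\ker(G'\to G)$ act as nontrivial
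deck transformations. So the identity component $H'$ of the preimage of
$H$ acts freely, and $N'/H'$ is a finite cover of $M$. The dimensions of
the orbits are unchanged, and $|\pi_1G'|<|\pi_1G|$. Since $\pi_1G$ is
finite, the process stops.
\end{proof}

We make these assumptions from now on. Choose maximal tori $S\subset H$
and $T\subset G$ with $S\subset T$, let $W$ be the Weyl group of $G$, and
put
\[
   r=\dim S,\qquad T'=T/S,\qquad X=N/S .
\]
The torus $T'$ acts on $X$, and $X\to M$ is a bundle with fibre $H/S$. In
particular $X$ has even dimension.

\subsection{The quadratic form}

\begin{Proposition}\label{p-anomaly}
There are a $W$-invariant integral form $I$ on $\ft$ and a character
$\chi$ of $T$ with the following properties.
\begin{enumerate}
\item[(a)] $p_1(TN)=I$ in $H^4(N_T;\Q)$.
\item[(b)] $I|_{\fs}=B_{\fh}$.
\item[(c)] $w_2(TN)=\chi$ in $H^2(N_T;\Z/2)$, and
$I(m)\equiv\chi(m)\pmod 2$ for $m\in\check T$.
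\item[(d)] $I(\check\alpha)$ is even for every coroot $\check\alpha$ of
$G$.
\end{enumerate}
\end{Proposition}

\begin{proof}
As an $H$-equivariant bundle, $TN$ is the sum of the pull-back of $TM$
and $N\times\fh$. In particular $N$ is string. So $w_2(TN)\in
H^2(N_T;\Z/2)$ vanishes on the fibre $N$, and it is the reduction of a
character $\chi$.

By Lemma~\ref{l-cover}, the transgression $H^1(N)\to H^2(BT)$ is zero
with any coefficients. The same holds for any torus mapping to $T$. Hence
$H^2(BS;\Z/2)$ injects into $H^2(N_S;\Z/2)$, and so $\fh-\C_\chi$ is a
virtual spin representation of $S$. Put
\[
   \ell=\half(TN-\C_\chi)\in H^4(N_T;\Z),\qquad
   \ell_0=\half(\fh-\C_\chi)\in H^4(BS;\Z).
\]
Since $M$ is string, $\ell$ restricts to $\ell_0$ on $N_S$ and to zero on
$N$.

The Serre spectral sequence of the pair $(N_T,N)$ over $(BT,\ast)$ gives
an exact sequence
\begin{equation}\label{eq-serre}
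   0\to H^4(BT;\Z)\to H^4(N_T,N;\Z)\to H^2(BT;\Z)\otimes H^2(N;\Z),
\end{equation}
and similarly for $S$. Lift $\ell$ to $\tilde\ell\in H^4(N_T,N;\Z)$. The
image of $\tilde\ell$ in $H^4(N_S,N;\Z)$ differs from $\ell_0$ by the
coboundary of a class in $H^3(N;\Z)$. After changing the lift we may
suppose that this image is $\ell_0$.

The class $2\tilde\ell+\chi^2$ is a lift of $p_1(TN)$. Now $p_1(TN)$ is
defined on $N_G$, and any two lifts differ by a coboundary, so
$2\tilde\ell+\chi^2$ comes from $H^4(N_G,N)$. Since $G$ is semisimple,
$H^4(N_G,N;\Q)=H^4(BG;\Q)$. Thus rationally
\[
   2\tilde\ell+\chi^2=I
\]
for a $W$-invariant form $I$. It satisfies (a). It satisfies (b) by the
injectivity in \eqref{eq-serre} for $S$.

It follows also that the image of $\tilde\ell$ in the last term of
\eqref{eq-serre} is torsion. Write it as $\sum z_i\otimes t_i$ with each
$t_i$ torsion. By Lemma~\ref{l-cover} the map $H_1(N;\Z)\to H_1(N_T;\Z)$
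is an isomorphism, so the $t_i$ extend to torsion classes on $N_T$. Then
$\phi=\tilde\ell-\sum z_it_i$ lies in $H^4(BT;\Z)$, and
$I=2\phi+\chi^2$. This shows that $I$ is integral and completes (c).

Finally let $\tilde G$ be the universal cover of $G$, with maximal torus
$\tilde T$. As $B\tilde G$ is $3$-connected, $w_2(TN)$ vanishes on
$N_{\tilde G}$, and hence on $N_{\tilde T}$. Since $H^2(B\tilde T;\Z/2)$
injects into $H^2(N_{\tilde T};\Z/2)$, the character $\chi$ is even on the
coroot lattice. This gives (d).
\end{proof}

We fix such a form, and abbreviate $A=A_T$ and $\cL=\cL(I)$.

\section{Invariant cohomology of Looijenga's line bundle}\label{sec-theta}

Because $I$ is $W$-invariant, the parts of $\ft$ belonging to distinct
simple factors of $\fg$ are orthogonal, and on each of them $I$ is
definite or zero. Let $\fg_+$ be the sum of the simple factors on which
$I$ is positive definite, and let $\fg_-$ be the sum of the others. Write
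$\ft=\ft_+\oplus\ft_-$ and $W=W_+\times W_-$ accordingly.

We shall use the following fact of Steinberg's twice.

\begin{Lemma}\label{l-steinberg}
Let a finite reflection group act on a Euclidean space $U$ without
nonzero fixed vectors. Then $\bigwedge^jU$ has no nonzero invariants for
$j>0$.
\end{Lemma}

\begin{proof}
The reflection in a unit vector $e$ sends $\beta\in\bigwedge^jU$ to
$\beta-2e\wedge\iota_e\beta$. If it fixes $\beta$, then
$\iota_e\beta=\iota_e(e\wedge\iota_e\beta)=0$. The vectors $e$ span $U$.
\end{proof}

\begin{Proposition}\label{p-theta}
Let $c\in H^r(A,\cL^{-1})$ be a $W$-invariant class whose restriction to
$A_S$ is not zero. Suppose that $c$ vanishes on the complement of
$\bigcup_{K\in\cK}A_K$, where $\cK$ is a finite set of subtori of $T$.
Then:
\begin{enumerate}
\item[(i)] the projection $\fs\to\ft_+$ is an isomorphism;
\item[(ii)] $I\geq B_{\fg_+}$ on $\ft_+$;
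\item[(iii)] the projection $\fk\to\ft_-$ is onto for some $K\in\cK$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Pull-back along an isogeny is injective on the cohomology of a line
bundle. So we may replace $\check T$ by the coroot lattice, at the cost of
replacing each $A_K$ by finitely many translates of an abelian subvariety
with the same Lie algebra. Then $A$, $\cL$ and $W$ are products over the
simple factors of $\fg$. In particular $A=A_+\times A_-$.

Consider one simple factor. If $I$ is positive definite there, then
$\cL^{-1}$ has cohomology only in the top degree. If $I$ is negative
definite, it has cohomology only in degree zero \cite[\S16]{Mumford}. If
$I$ is zero, the cohomology is the exterior algebra of the reflection
representation, and by Lemma~\ref{l-steinberg} the invariants lie in
degree zero. Therefore
\[
   H^*(A,\cL^{-1})^W=H^{\dim\ft_+}(A_+,\cL^{-1})^{W_+}\otimes
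   H^0(A_-,\cL^{-1})^{W_-}.
\]
It follows that $\dim\ft_+=r$, and that $c=\sum a_k\otimes\theta_k$ with
the $a_k$ linearly independent and the $\theta_k$ nonzero.

If $\fs\to\ft_+$ were not an isomorphism, then the image of $A_S$ in
$A_+$ would have dimension less than $r$. Each $a_k$ would restrict to
zero on $A_S$, and so would $c$. This proves (i).

If $\theta_1(y)\neq0$, then $c$ is nonzero on $A_+\times\{y\}$, so this
fibre meets $\bigcup A_K$. Such points $y$ are dense in $A_-$. This proves
(iii).

The argument for (ii) is that of \cite{Looijenga}. The group $W_+$ acts
on the invariant volume form of $A_+$ by the determinant. So by Serre
duality there is a nonzero section $f$ of $\cL$ over $A_+$ with
$f(wv)=\det(w)f(v)$. Let $\alpha$ be a root of $\fg_+$, and suppose that
$\alpha(v)=\omega\in\Lambda$. Then $s_\alpha v=v-\check\alpha\omega$, and
$I(\check\alpha,v)=\omega I(\check\alpha)/2$ by the invariance of $I$.
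Now \eqref{eq-auto} and Proposition~\ref{p-anomaly}(d) give
$f(s_\alpha v)=f(v)$, so $f(v)=0$. Hence $f/\prod_{\alpha>0}\sigma(\alpha)$
is a nonzero holomorphic section of $\cL(I-B_{\fg_+})$ over $A_+$, and
$I-B_{\fg_+}\geq0$ on $\ft_+$.
\end{proof}

\section{The class of the total space}\label{sec-class}

Every isotropy group of $T$ on $N$ meets $S$ trivially, and so has
dimension at most $\dim T'$. Let $\cK$ be the finite set of isotropy
groups of exactly this dimension. It is permuted by $W$. Each $K\in\cK$
maps isomorphically onto $T'$, so
\begin{equation}\label{eq-split}
   T=S\times K,\qquad \check T=\check S\oplus\check K,\qquad
   A=A_S\times A_K .
\end{equation}
Put $Z=\bigcup_{K\in\cK}A_K$. This is a $W$-invariant subset of $A$, empty
or of pure codimension $r$. In this section we prove the following.

\begin{Proposition}\label{p-class}
There is a $W$-invariant class $c\in H^r(A,\cL^{-1})$ which vanishes on
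$A\smallsetminus Z$, and whose restriction to $A_S$ is nonzero if
$\Wit(M)\neq0$.
\end{Proposition}

\subsection{The contribution of a fixed component}

Orient $N$. Fix a basis of the characters of $S$. This orients the fibres
of $N\to X$, and hence $X$. It also gives coordinates $h_1,\dots,h_r$ on
$V_S$, and we write $dh=dh_1\wedge\dots\wedge dh_r$.

A character $\mu$ of $T$ gives a $T'$-equivariant line bundle
$L_\mu=(N\times\C_\mu)/S$ over $X$. Let $u\in H^2(X;V_S)$ be the class
such that $\mu(u)=c_1(L_\mu)$ for all $\mu$.

Let $K\in\cK$, let $\tilde F$ be a component of $N^K$, and put
$F=\tilde F/T=\tilde F/S$. The manifolds $F$ obtained in this way are
precisely the components of $X^{T'}$. For $\varepsilon\in V_{T'}$ let
$\varepsilon_F$ be its lift to $V_K$. The equivariant first Chern class of
$L_\mu|_F$, as a function of $\varepsilon$, is $\mu(\varepsilon_F+u)$.

Decompose the normal bundle of $\tilde F$ under $K$, choose the sign of
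each weight, and extend each weight to a character $w$ of $T$. The normal
bundle then takes the form $\bigoplus_w E_w\otimes\C_w$, where the $E_w$
are complex vector bundles pulled back from $F$. List the Chern roots of
all the $E_w$ as $y_j$, with corresponding characters $w_j$. Restricting
Proposition~\ref{p-anomaly}(a) to $\tilde F$ gives
\begin{equation}\label{eq-p1}
   p_1(F)+\sum_j\bigl(w_j(v)+y_j\bigr)^2=I(v)
   \qquad\text{for } v=\kappa+u,\ \kappa\in V_K .
\end{equation}

Choose also a basis $x_1,\dots,x_r$ of the characters of $T/K$, and put
$u_i=x_i(u)$. The class $u_i$ is the Chern class of
$(\tilde F\times\C_{x_i})/T$, so it is defined without reference to $S$.
The orientation of $N$, the complex structure on the normal bundle, and
the basis $x_i$ together orient $F$. Define
\begin{equation}\label{eq-cF}
   c_F=\int_F\ \frac{\cW(TF)}{\prod_j\sigma\bigl(w_j(v)+y_j\bigr)}
   \left[\frac{1}{(x_1(v)-u_1)\cdots(x_r(v)-u_r)}\right].
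\end{equation}
Here everything is expanded in the nilpotent classes $y_j$ and $u_i$. Thus
$c_F$ is a section of $\cH^r_{V_K}(\cO)$ on the open subset of $V_T$ where
no $w_j(v)$ lies in $\Lambda$.

\begin{Lemma}\label{l-choices}
The section $c_F$ is independent of the extensions $w$, of the signs of
the weights, and of the basis $x_i$.
\end{Lemma}

\begin{proof}
Changing $w$ by $\sum n_ix_i$ changes $w(v)+y_j$ by
$\sum n_i(x_i(v)-u_i)$, which annihilates the fraction. Changing the sign
of a weight multiplies both the product of sigma functions and the
orientation of $F$ by $(-1)^{\operatorname{rank}E_w}$. A change of basis
multiplies both the fraction and the orientation of $F$ by its
determinant, which is $\pm1$.
\end{proof}

\begin{Lemma}\label{l-periodic}
Under translation by $\check K\otimes\Lambda$, the section $c_F$
transforms as a section of $\cL^{-1}$.
\end{Lemma}

\begin{proof}
Let $m\in\check K$ and $\omega\in\Lambda$. Translation by $m\omega$ fixes
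the $x_i$. It multiplies the product of sigma functions by
\[
   \psi(\omega)^{\sum w_j(m)}\exp\Bigl(\eta(\omega)\sum_j
   w_j(m)\bigl(w_j(v)+y_j+\omega w_j(m)/2\bigr)\Bigr).
\]
Modulo the elements $x_i(v)-u_i$, which annihilate the fraction, $v$ has
the form $\kappa+u$ with $\kappa\in V_K$. Differentiating \eqref{eq-p1}
once and then twice in the direction $m$ gives
\[
   \sum_j w_j(m)\bigl(w_j(v)+y_j\bigr)=I(m,v),\qquad
   \sum_j w_j(m)^2=I(m).
\]
In particular $\sum w_j(m)\equiv I(m)\pmod2$. So the factor above is the
one in \eqref{eq-auto}.
\end{proof}

By Lemma~\ref{l-periodic} and \eqref{eq-split}, $c_F$ descends to $A_K$.
The sum of all the $c_F$ is therefore a section $c^\circ$ of
$\cH^r_Z(\cL^{-1})$, defined outside a nowhere dense analytic subset of
$Z$. The normalizer of $T$ in $G$ preserves the orientation of $N$ and
permutes the $\tilde F$, and \eqref{eq-cF} involves only the oriented
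$T$-manifold $N$. So Lemma~\ref{l-choices} implies the following.

\begin{Corollary}\label{c-invariant}
The section $c^\circ$ is $W$-invariant. \qed
\end{Corollary}

\subsection{Cancellation of poles}\label{sec-transfer}

Let $\pi\colon A\to A_{T'}$ be the projection. It maps each $A_K$
isomorphically onto $A_{T'}$. Let $f$ be a holomorphic section of $\cL$
near the finite set $Z\cap\pi^{-1}(\varepsilon^0)$. For general
$\varepsilon$ near $\varepsilon^0$, let $\cR(f)(\varepsilon)$ be the sum
of the residues of $f\,c^\circ\,dh$ on the fibre
$\pi^{-1}(\varepsilon)$. Choosing each basis $x_i$ to restrict to our
basis of the characters of $S$, we find
\begin{equation}\label{eq-R}
   \cR(f)(\varepsilon)=\sum_F\int_F
   \frac{f(\varepsilon_F+u)\,\cW(TF)}
        {\prod_j\sigma\bigl(w_j(\varepsilon_F+u)+y_j\bigr)} .
\end{equation}
The arguments of $\sigma$ are the equivariant Chern roots of the normal
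bundle of $F$ in $X$.

\begin{Lemma}\label{l-transfer}
The function $\cR(f)$ is holomorphic at $\varepsilon^0$. If
$\varepsilon^0=0$, then
\[
   \cR(f)(0)=\int_X f(u)\,\cW(TX).
\]
\end{Lemma}

\begin{proof}
The second assertion is the localization formula in equivariant
cohomology \cite{AB}. We prove the first.

By \eqref{eq-R}, for $k$ large $\cR$ is a map of coherent sheaves
\[
   \pi_*(\cL/\mathcal I^k\cL)\longrightarrow\cO(D).
\]
Here $\mathcal I$ is the ideal of $Z$, and $D$ is an effective divisor on
$A_{T'}$ supported on the kernels of the nonzero characters
$\varepsilon\mapsto w_j(\varepsilon_F)$. The image of this map in
$\cO(D)/\cO$ is a coherent subsheaf, so its support is a union of
irreducible components of $D$. It is therefore enough to prove the
assertion at one point of each component.

A component has an equation $\mu(\varepsilon)=a$, where $\mu$ is a
primitive character and $a\in C$ is a torsion point. It contains the point
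$m\otimes a$, for any cocharacter $m$ with $\mu(m)=1$. The point $a$ is
represented by a rational multiple of a primitive vector
$\omega\in\Lambda$. Formula \eqref{eq-R} is homogeneous under simultaneous
rescaling of $\Lambda$, $\varepsilon$ and the classes of degree two. So we
may suppose that
\[
   \omega=2\pi i,\qquad \Lambda=2\pi i(\Z+\tau\Z),\qquad
   \varepsilon^0\in2\pi i\,\ft',
\]
with $\operatorname{Im}\tau>0$.

Put $q=e^{2\pi i\tau}$ and $b=\eta(2\pi i)/4\pi i$. Then
$\sigma(z)=e^{bz^2}s(z)$, where
\[
   s(z)=(e^{z/2}-e^{-z/2})\prod_{n\geq1}
   \frac{(1-q^ne^z)(1-q^ne^{-z})}{(1-q^n)^2}.
\]
By \eqref{eq-auto} and Proposition~\ref{p-anomaly}(c),
\[
   e^{-bI(v)}f(v)=e^{\chi(v)/2}\,\varphi(e^v),
\]
where $\varphi$ is holomorphic near the finitely many points
$e^{\varepsilon^0_F}$ of the complex torus $\check T\otimes\C^\times$. By
\eqref{eq-p1}, the sum \eqref{eq-R} is unchanged if we replace $\sigma$ by
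$s$ throughout, including in $\cW$, and $f$ by $e^{\chi/2}\varphi$. Call
the resulting expression $\cR'(\varphi)(\varepsilon,q)$.

Let $P(\varepsilon)$ be a high power of
$\prod_{F,j}(e^{w_j(\varepsilon_F)}-1)$, and let $\rho<1$. Since
$|e^{w_j(\varepsilon_F^0)}|=1$, the function $P\,\cR'(\varphi)$ is
holomorphic in $(\varepsilon,q)$ for $|q|<\rho$ and $\varepsilon$ near
$\varepsilon^0$.

Suppose first that $\varphi$ is a character $\mu$. By
Proposition~\ref{p-anomaly}(c), $X$ has a spin$^c$ structure with
determinant $L_\chi$, and a finite cover of $T'$ acts on it. By the
Lefschetz formula \cite{AS}, the coefficient of $q^n$ in $\cR'(\varphi)$
is the equivariant index of the Dirac operator twisted by the coefficient
of $q^n$ in
\[
   L_\mu\otimes\bigotimes_{l\geq1}\Sym_{q^l}(TX\otimes\C-\dim X).
\]
This index is an entire function of $\varepsilon$. Thus every Taylor
coefficient in $q$ of $P\,\cR'(\varphi)$ is divisible by $P$, and so is
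$P\,\cR'(\varphi)$ itself. By linearity the same holds for every Laurent
polynomial $\varphi$.

A general $\varphi$ agrees with a Laurent polynomial to any prescribed
order at the points $e^{\varepsilon^0_F}$. So for our fixed $q$, the germ
$P\,\cR'(\varphi)$ lies in $(P)+\mathfrak m^k$ for every $k$, where
$\mathfrak m$ is the maximal ideal at $\varepsilon^0$. By Krull's
intersection theorem it lies in $(P)$.
\end{proof}

\subsection{The global class}

\begin{Lemma}\label{l-extend}
The section $c^\circ$ extends uniquely to a global section of
$\cH^r_Z(\cL^{-1})$.
\end{Lemma}

\begin{proof}
Uniqueness follows from (L2), so we may work near a point $a\in Z$. Use a
splitting $A=A_S\times A_{T'}$, with local coordinates
$(h,\varepsilon)$. The components of $Z$ through $a$ are graphs
$h=h^K(\varepsilon)$. For $k$ large, each of the polynomials
\[
   P_i=\prod_K\bigl(h_i-h_i^K(\varepsilon)\bigr)^k\qquad(1\leq i\leq r)
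\]
annihilates $c^\circ$ near $a$. By Weierstrass division,
$\cO_{A,a}/(P_1,\dots,P_r)$ is a free module of finite rank over the local
ring of $A_{T'}$ at $\pi(a)$. As $P_i$ is a monic polynomial in the single
variable $h_i$, the pairing
\[
   (f,g)\longmapsto\Res\,[\,fg\,dh/P_1\cdots P_r\,]
\]
on this module is perfect.

Extend germs of sections of $\cL$ at $a$ by zero near the other points of
$Z$ in the same fibre. By Lemma~\ref{l-transfer}, $\cR$ is then a linear
functional on the module. So there is a germ $g$ of a section of
$\cL^{-1}$ such that
\begin{equation}\label{eq-g}
   \cR(f)=\Res\,[\,fg\,dh/P_1\cdots P_r\,]\qquad\text{for all } f .
\end{equation}

Let $Z'\supset Z$ be the zero set of the $P_i$. On a general nearby fibre
of $\pi$, the sections $[g/P_1\cdots P_r]$ and $c^\circ$ have the same
residues against every $f$, and so they are equal there. In particular
the fraction vanishes at the general points of $Z'\smallsetminus Z$. By
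(L2) it is a section of $\cH^r_Z(\cL^{-1})$ extending $c^\circ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-class}]
The extension of $c^\circ$ is $W$-invariant, by
Corollary~\ref{c-invariant} and uniqueness. Let $c$ be the class it
defines by (L1).

By Proposition~\ref{p-anomaly}(b), the product
$\Delta=\prod\sigma(\alpha)$ over the positive roots of $H$ is a global
section of $\cL|_{A_S}$. Extend it in any way to a germ at $0\in A$. By
\eqref{eq-split}, $A_S$ meets $Z$ at most in the origin. So by (L4),
\eqref{eq-g} and Lemma~\ref{l-transfer}, the trace of
$\Delta\,c|_{A_S}\,dh$ is a nonzero constant times
\[
   \cR(\Delta)(0)=\int_X\cW(TX)\prod_{\alpha>0}\sigma(\alpha(u)).
\]
The tangent bundle along the fibres of $X\to M$ is
$\bigoplus_{\alpha>0}L_\alpha$, and the Euler characteristic of $H/S$ is
the order of the Weyl group $W_H$ of $H$. Hence the last integral is
\[
   \int_X\cW(TM)\prod_{\alpha>0}\alpha(u)=\pm|W_H|\,\Wit(M). \qedhere
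\]
\end{proof}

\section{The vanishing theorem}\label{sec-vanishing}

\subsection{An average over the Weyl group}

\begin{Lemma}\label{l-average}
Let a finite reflection group $W_1$ act on a Euclidean space $U\neq0$
without nonzero fixed vectors. Let $E$ be an endomorphism of $U$ with
$|Ey|\geq|y|$ for all $y$. Then $w\mapsto|\det(w-E)|$ is not a nonzero
constant function on $W_1$.
\end{Lemma}

\begin{proof}
The map $E$ is invertible, and $\det(w-E)=\det(-E)\det(1-E^{-1}w)$. The
eigenvalues of $E^{-1}w$ lie in the closed unit disc, so
$\det(1-E^{-1}w)\geq0$. If the lemma were false, this determinant would
therefore be independent of $w$. Since $W_1$ contains a reflection, we
would get
\[
   \sum_{w}\det(w)\det(1-E^{-1}w)=0 .
\]
On the other hand $\det(w)=\det(w^{-1})$, so the summand is
\[
   \det(w^{-1}-E^{-1})=\det(-E^{-1})\sum_j(-1)^j
   \tr\bigl(\textstyle\bigwedge^jE\circ\bigwedge^jw^{-1}\bigr).
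\]
By Lemma~\ref{l-steinberg} the terms with $j>0$ sum to zero over $W_1$.
The total is $|W_1|\det(-E^{-1})$, which is not zero.
\end{proof}

\subsection{The proof}

\begin{Theorem}\label{t-main}
If $\Wit(M)\neq0$, then every $G$-orbit in $N$ has dimension $\dim H$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{l-cover} and Proposition~\ref{p-class} we may apply
Proposition~\ref{p-theta}. Let $K\in\cK$ be as in (iii). By (i) we have
$\dim\fk=\dim\ft_-$, so there are linear maps $P\colon\ft_+\to\ft_-$ and
$Q\colon\ft_-\to\ft_+$ with
\[
   \fs=\{(x,Px)\},\qquad \fk=\{(Qy,y)\}.
\]
Put $J=I-B_{\fg_+}$. By (ii) and the definition of $\ft_-$,
\[
   J(x,y)=J_+(x)-J_-(y),
\]
where $J_+$ and $J_-$ are positive semidefinite and Weyl-invariant.

\emph{The sign of $J$ on $\fs$.} A nonzero ideal of a compact Lie algebra
meets every maximal abelian subalgebra nontrivially. So by (i) the
projection $\fh\to\fg_+$ is injective. Proposition~\ref{p-anomaly}(b)
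gives
\begin{equation}\label{eq-Js}
   J|_{\fs}=-B_{\fg_+/\fh}\leq0 .
\end{equation}

\emph{The sign of $J$ on $\fk$.} Let $p\in N^K$, with isotropy group
$G_p$ and slice representation $\nu$. Any torus in $G_p$ is conjugate to a
subtorus of $T$ which fixes a point of $N$, and so has dimension at most
$\dim K$. Thus $K$ is a maximal torus of $G_p$. As before, the projection
$\fg_p\to\fg_-$ is injective. Now $T_pN=\fg/\fg_p\oplus\nu$, and
restricting Proposition~\ref{p-anomaly}(a) to $p$ gives
$I|_{\fk}=B_{T_pN}$. Hence
\begin{equation}\label{eq-Jk}
   J|_{\fk}=B_{\fg_-/\fg_p}+B_\nu\geq0 .
\end{equation}

\emph{The form $J_-$ is zero.} By \eqref{eq-Js} and \eqref{eq-Jk},
\begin{equation}\label{eq-expand}
   J_-(PQy)\ \geq\ J_+(Qy)\ \geq\ J_-(y)\qquad(y\in\ft_-).
\end{equation}
Write $\ft_-=\ft_0\oplus\ft_1$, where $\ft_0$ and $\ft_1$ belong to the
simple factors on which $I$ is zero and negative definite respectively.
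Let $W_1$ be the Weyl group of the latter factors. By \eqref{eq-expand},
the kernel of the composition
\[
   \ft_-\xrightarrow{\ PQ\ }\ft_-\longrightarrow\ft_1
\]
is contained in $\ft_0$. For reasons of dimension it equals $\ft_0$. So
$PQ$ preserves $\ft_0$. It induces an endomorphism $E$ of
$\ft_1=\ft_-/\ft_0$ which does not decrease lengths for the Euclidean
structure $J_-$.

For $w\in W_1$ the torus $wK$ again lies in $\cK$, so
$\check T=\check S\oplus w\check K$ by \eqref{eq-split}. Thus the map
\[
   \fs\oplus\fk\to\ft,\qquad (v,v')\mapsto v+wv'
\]
carries the lattice $\check S\oplus\check K$ onto $\check T$ for every
$w$. The absolute value of its determinant is therefore a nonzero
constant. In the coordinates $(x,y)$ this determinant is
\[
   \det\begin{pmatrix}1&Q\\P&w\end{pmatrix}=\det(w-PQ)
   =\det\bigl(1-PQ|_{\ft_0}\bigr)\,\det(w-E).
\]
By Lemma~\ref{l-average}, $\ft_1=0$. That is, $J_-=0$.

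\emph{Conclusion.} Now \eqref{eq-Js} gives $J_+\leq0$, so $J=0$. By
\eqref{eq-Js} again, $S$ acts trivially on $\fg_+/\fh$. The subspace of
$\fg_+$ fixed by $S$ is $\ft_+$, which lies in the image of $\fh$. Hence
$\fh\cong\fg_+$. In the same way \eqref{eq-Jk} shows that
$\fg_p\cong\fg_-$, and also that $K$ acts trivially on $\nu$. Since $K$ is
a maximal torus of $G_p$, the identity component of $G_p$ acts trivially
on $\nu$.

By the slice theorem, all the orbits near $p$ have dimension
\[
   \dim\fg-\dim\fg_p=\dim\fg_+=\dim H .
\]
Orbits of maximal dimension are dense in $N$, so no orbit has larger
dimension. None has smaller dimension, because $H$ acts freely.
\end{proof}

\section{Biquotients}\label{sec-biq}

\subsection{Reduction to the semisimple case}

\begin{Theorem}\label{t-biq}
If $M=\Gamma/\!/H$ is a string biquotient and $\dim M>0$, then
$\Wit(M)=0$.
\end{Theorem}

\begin{proof}
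Some finite cover of $\Gamma$ is a product $\Gamma_0\times R$, with
$\Gamma_0$ connected and semisimple and $R$ a torus. Replace $\Gamma$ by
this cover, and $H$ by the identity component of its preimage. An element
of the new group which has a fixed point covers the identity map of the
old $\Gamma$, and so it acts trivially. We thus obtain a biquotient which
finitely covers $M$, and we may assume that $\Gamma=\Gamma_0\times R$.

The group $H$ acts on the factor $R$ by translations, through a
homomorphism $\delta\colon H\to R$. Suppose that $\delta$ is not onto. A
circle in $R$ which is not contained in $\delta(H)$ acts on $M$. It has no
fixed points, since it has none in $R/\delta(H)$. So all the Pontrjagin
numbers of $M$ vanish.

If $\delta$ is onto, then $M=\Gamma_0/\ker\delta$. Let $N=\Gamma_0$, and
let $G$ be the quotient of $\Gamma_0\times\Gamma_0$ by the kernel of its
action on $N$. The image of $\ker\delta$ in $G$ acts freely, with quotient
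$M$. The only $G$-orbit is $N$, whose dimension exceeds that of this image
by $\dim M$. Theorem~\ref{t-main} applies.
\end{proof}

\subsection{What the argument does not give}

Our theorems concern the Witten genus as a modular form. They say nothing
about the torsion in its refinements with values in real $K$-theory or in
topological modular forms. Nor do they extend to biquotients the theorem
of Hirzebruch and Slodowy \cite{HS} that the Ochanine genus of a
homogeneous spin manifold is determined by its signature. For that genus
the analogue of $\Delta$ has poles, so the pairing at the end of
\S\ref{sec-class} is no longer determined by the cohomology class $c$.

\begin{thebibliography}{99}

\bibitem{Ando} M. Ando, \emph{The sigma orientation for analytic
circle-equivariant elliptic cohomology}, Geom. Topol. 7 (2003), 91--153.

\bibitem{AB} M.\,F. Atiyah and R. Bott, \emph{The moment map and
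equivariant cohomology}, Topology 23 (1984), 1--28.

\bibitem{AS} M.\,F. Atiyah and I.\,M. Singer, \emph{The index of elliptic
operators: III}, Ann. of Math. 87 (1968), 546--604.

\bibitem{BEHT} F. Benini, R. Eager, K. Hori and Y. Tachikawa,
\emph{Elliptic genera of 2d $\mathcal N=2$ gauge theories}, Comm. Math.
Phys. 333 (2015).

\bibitem{BT} R. Bott and C. Taubes, \emph{On the rigidity theorems of
Witten}, J. Amer. Math. Soc. 2 (1989), 137--186.

\bibitem{ChenHan} Q. Chen and F. Han, \emph{Witten genus and string
complete intersections}, Pacific J. Math. 238 (2008).

\bibitem{Dessai} A. Dessai, \emph{The Witten genus and $S^3$-actions on
manifolds}, preprint, Mainz (1994); see also \emph{Spin$^c$-manifolds with
Pin(2)-action}, Math. Ann. 315 (1999).

\bibitem{DessaiSurvey} A. Dessai, \emph{Some geometric properties of the
Witten genus}, in: Alpine perspectives on algebraic topology, Contemp.
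Math. 504, Amer. Math. Soc. (2009).

\bibitem{Eschenburg} J.-H. Eschenburg, \emph{Freie isometrische Aktionen
auf kompakten Lie-Gruppen mit positiv gekr\"ummten Orbitr\"aumen},
Schriftenreihe Math. Inst. Univ. M\"unster 32 (1984).

\bibitem{GKS} S. Goette, M. Kerin and K. Shankar, \emph{Highly connected
$7$-manifolds and non-negative sectional curvature}, Ann. of Math. 191
(2020).

\bibitem{GH} P. Griffiths and J. Harris, \emph{Principles of algebraic
geometry}, Wiley (1978).

\bibitem{GZ} K. Grove and W. Ziller, \emph{Curvature and symmetry of
Milnor spheres}, Ann. of Math. 152 (2000).

\bibitem{Hartshorne} R. Hartshorne, \emph{Residues and duality}, Lecture
Notes in Math. 20, Springer (1966).

\bibitem{HS} F. Hirzebruch and P. Slodowy, \emph{Elliptic genera,
involutions, and homogeneous spin manifolds}, Geom. Dedicata 35 (1990).

\bibitem{Liu} K. Liu, \emph{On modular invariance and rigidity theorems},
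J. Differential Geom. 41 (1995), 343--396.

\bibitem{Looijenga} E. Looijenga, \emph{Root systems and elliptic curves},
Invent. Math. 38 (1976), 17--32.

\bibitem{Martin} S. Martin, \emph{Symplectic quotients by a nonabelian
group and by its maximal torus}, arXiv:math/0001002.

\bibitem{Mumford} D. Mumford, \emph{Abelian varieties}, Oxford University
Press (1970).

\bibitem{ST} L. Schwachh\"ofer and W. Tuschmann, \emph{Metrics of positive
Ricci curvature on quotient spaces}, Math. Ann. 330 (2004).

\bibitem{Singhof} W. Singhof, \emph{On the topology of double coset
manifolds}, Math. Ann. 297 (1993).

\bibitem{Stolz} S. Stolz, \emph{A conjecture concerning positive Ricci
curvature and the Witten genus}, Math. Ann. 304 (1996), 785--800.

\bibitem{Totaro} B. Totaro, \emph{Curvature, diameter, and quotient
manifolds}, Math. Res. Lett. 10 (2003).

\bibitem{WiemelerNote} M. Wiemeler, \emph{A note on torus actions and the
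Witten genus}, Pacific J. Math. 286 (2017); arXiv:1507.00597.

\bibitem{WiemelerToric} M. Wiemeler, \emph{On a conjecture of Stolz in the
toric case}, Proc. Amer. Math. Soc. 152 (2024).

\end{thebibliography}

\end{document}
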